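# Approximating modified log-Sobolev and entropy contraction constants in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the computation of the optimal constants in two entropy inequalities: the strong data processing inequality for a finite channel with a given input distribution, and the modified log-Sobolev inequality for a finite Markov chain. The entropy contraction gap and the modified log-Sobolev constant are shown to be approximable within a universal factor in randomized polynomial time, with no assumption of reversibility or sparsity. The algorithm returns a distribution that attains its estimate. It builds test functions from short random programs and solves one concave maximization for each. A change-of-measure argument compares each program with the same program started from an unknown near-extremal distribution.

*AMS subject classifications.* Primary 60J10, 68W25; secondary 94A17.

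*Keywords.* Approximation algorithms, change of measure, modified log-Sobolev inequality, relative entropy, strong data processing inequality.

## 1. Introduction

Functional inequalities have long been a principal tool for bounding the convergence of finite Markov chains. The surveys by Saloff-Coste (1997) and Montenegro and Tetali (2006) describe the methods and many applications.

Among these inequalities, those that control relative entropy often give the sharpest bounds. In continuous time the relevant one is the modified log-Sobolev inequality; see Bobkov and Tetali (2006). In discrete time it is the strong data processing inequality; see Ahlswede and Gács (1976) and Raginsky (2016). Unlike the spectral gap, their optimal constants are defined by nonconvex problems. Saloff-Coste (1997, Section 2.2.2) asked whether the ordinary log-Sobolev constant can be computed or estimated. Faust and Fawzi (2024) took this up as an algorithmic problem and extended it to both entropy constants.

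In this paper, we show that both can be estimated within a universal factor in polynomial time. There are two main devices. The first is an inequality that compares the resolvents of two Markov chains with different stationary laws (Lemma 1). The second is a nested sequence of penalized minimizations. Together with a change of measure, it shows that a short random search must find a good test function (Section 3.3).

More precisely, let $\pi$ be a strictly positive distribution on a set $\mathcal X$ of $n\ge2$ points, and let $T$ be a stochastic matrix from $\mathcal X$ to a finite set $\mathcal Y$. Write $D$ for relative entropy. For $\mu\ll\nu$, the entropy lost in the channel is
$$
\Delta(\mu\|\nu)=D(\mu\|\nu)-D(\mu T\|\nu T).
$$
The *entropy contraction gap* is
$$
\kappa=\kappa(\pi,T)=\inf_{\mu\ne\pi}\frac{\Delta(\mu\|\pi)}{D(\mu\|\pi)},
$$
so that $1-\kappa$ is the strong data processing constant $\eta_{\rm KL}(\pi,T)$.

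For an irreducible transition matrix $P$ with stationary law $\pi$, and a strictly positive distribution $\mu=f\pi$, put
$$
\mathcal I(\mu)=\sum_{x,x'}\mu(x)P(x,x')\log\frac{f(x)}{f(x')},
\qquad
\alpha=\inf_{\mu\ne\pi}\frac{\mathcal I(\mu)}{D(\mu\|\pi)}.
$$
Here $\mathcal I(\mu)$ is the Dirichlet form $\mathcal E(f,\log f)$, and $\alpha$ is the *modified log-Sobolev constant*. We prove two theorems.

**Theorem 1** *(Entropy Contraction).* There are a universal constant $C$ and a randomized polynomial-time algorithm with the following property. Given $(\pi,T)$, the algorithm returns a distribution $\mu\neq\pi$ that, with probability at least $2/3$, satisfies
$$
\Delta(\mu\|\pi)\le C\kappa\,D(\mu\|\pi).
$$

**Theorem 2** *(Modified Log-Sobolev Constant).* There is a randomized polynomial-time algorithm with the following property. Given any irreducible $P$, it returns a strictly positive $\mu\ne\pi$ that, with probability at least $2/3$, satisfies
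$$
\mathcal I(\mu)\le 16C\alpha\,D(\mu\|\pi).
$$

In each case the ratio attained by $\mu$ is always an upper bound for the constant. Repetition makes the probability of a poor estimate exponentially small.

The most closely related work is that of Faust and Fawzi (2024). They obtained certified bounds from a hierarchy of semidefinite programs, and proved its convergence for the ordinary log-Sobolev constant, but without a rate. The best general polynomial-time guarantee that we know for $\kappa$ or $\alpha$ is the factor $O(\log(1/\pi_*))$, with $\pi_*=\min_x\pi(x)$. It comes from comparison with the spectral gap (Diaconis and Saloff-Coste, 1996; Miclo, 1997; Bobkov and Tetali, 2006), and is at least of order $\log n$. For reversible chains whose positive transition probabilities are at least $1/d$, the $L^2$ mixing time determines $\alpha$ within $O(\log d\,\log\log(1/\pi_*))$, by the comparison of Salez, Tikhomirov and Youssef (2023); see also Salez and Youssef (2025). Such comparisons cannot give a universal factor. Indeed, Caputo, Chen, Gu and Polyanskiy (2024) showed that the log-Sobolev constant, the contraction gaps, $\alpha$ and the spectral gap can all be separated by arbitrarily large factors. Ordentlich and Polyanskiy (2022) reduced the supremum of $\eta_{\rm KL}(\pi,T)$ over all $\pi$ to binary inputs, which is a different problem from that for a given $\pi$.

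Several ingredients have precedents. Guessing a few points of a hidden solution is used for dense subgraphs by Bhaskara et al. (2010). Conditioning controlled by an entropy potential appears in Barak, Raghavendra and Steurer (2011). Martingales of measures are the basis of the localization schemes of Chen and Eldan (2022). Our change of measure uses the truncation of likelihood ratios familiar from importance sampling (Chatterjee and Diaconis, 2018).

Section 2 fixes the conventions. Theorem 1 is proved in Section 3, and Theorem 2 is deduced from it in Section 4. The main argument is in Section 3.3, which treats distributions whose entropy lies at a single scale. Section 3.4 removes that restriction. Section 5 contains the proofs of the lemmas, and the Appendix deals with finite precision.

## 2. Conventions and basic inequalities

All inputs are explicit arrays of rational numbers, and running times are measured against their binary length. Logarithms are natural, and $\log_+=\max(\log,0)$. We discard outputs $y$ with $\pi T(y)=0$.

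For a distribution $\mu$, write $\mu^y(x)=\mu(x)T(x,y)/\mu T(y)$ for the posterior given $y$. When $\mu T(y)=0$, set $\mu^y=\pi^y$. The chain rule gives
$$
\Delta(\mu\|\nu)=\sum_y\mu T(y)\,D(\mu^y\|\nu^y)\ge0. \tag{1}
$$
For a parameter $\tau>0$, define the stochastic matrices
$$
K_\mu(x,x')=\sum_yT(x,y)\mu^y(x'),\qquad
G_\mu=\frac1{1+\tau}\sum_{k\ge0}\Big(\frac{\tau}{1+\tau}\Big)^kK_\mu^k .
$$
Both leave $\mu$ invariant.

For $s,t\ge0$ let $d(s,t)=s\log(s/t)-s+t$, with the usual conventions at zero. This function is jointly convex and homogeneous of degree one. If $\langle s,t\rangle$ denotes the interval between $s$ and $t$, then
$$
d(s,t)=\int_{\langle s,t\rangle}\frac{|s-z|}{z}\,dz, \tag{2}
$$
and
$$
\max\Big\{(\sqrt s-\sqrt t)^2,\ \frac{(s-t)^2}{2\max(s,t)}\Big\}\le d(s,t)\le\frac{(s-t)^2}{t}. \tag{3}
$$

Let $(X,Y)$ have law $\pi(x)T(x,y)$, with expectation $\mathbb E$. For $\mu=f\pi$, put $\bar f(y)=\mathbb E(f(X)\mid Y=y)$. Then
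$$
D(\mu\|\pi)=\mathbb E\,d(f(X),1),\qquad
\Delta(\mu\|\pi)=\mathbb E\,d(f(X),\bar f(Y))=\min_{h\ge0}\mathbb E\,d(f(X),h(Y)). \tag{4}
$$
In particular, $\Delta(\cdot\|\pi)$ is convex.

Finally, for nonconstant $h$ define
$$
R(h)=\frac{\mathbb E\operatorname{Var}(h(X)\mid Y)}{\operatorname{Var}h(X)},\qquad \gamma=\min_hR(h).
$$
The number $\gamma$ is the spectral gap of the reversible chain $K_\pi$.

**Remarks.** Taking $T=P$ gives the one-step entropy contraction of any discrete-time chain. If $\mathcal X$ is a set of spin configurations and $T$ erases a random block of coordinates, then $\kappa$ is the optimal constant for block factorization of entropy. Approximate tensorization is the case of single sites. The running time is then polynomial in the numbers of configurations and blocks.

Theorem 1 approximates $1-\eta_{\rm KL}$, and gives no multiplicative approximation of $\eta_{\rm KL}$ itself. The constant $C$ and the degree of the polynomial are very large, and we have not tried to optimize them.

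## 3. Proof of Theorem 1

Section 3.1 describes the search procedure, and Section 3.2 states the lemmas needed to analyze it. The proof then has two stages. We first show that the search succeeds if some distribution of a special form loses little entropy. We then show that either such a distribution exists or the spectral gap already approximates $\kappa$.

### 3.1. Methodology

Fix a threshold $a>0$. We seek a distribution $\xi$ with $\Delta(\xi\|\pi)<aD(\xi\|\pi)$. For a distribution $\nu$, define
$$
V(\nu)=\max_\xi\Big\{\sum_x\xi(x)\log\frac{\nu(x)}{\pi(x)}-\frac1a\Delta(\xi\|\pi)\Big\}. \tag{5}
$$
The objective is concave in $\xi$. Its first term equals $D(\xi\|\pi)-D(\xi\|\nu)$. Hence any $\xi$ at which the objective is positive has the property we seek. The difficulty is to find a suitable $\nu$.

A *program* of length $s$ is a list of $s$ instructions. Starting from $\nu_0=\pi$, it produces distributions $\nu_1,\dots,\nu_s$. The $i$th instruction is one of the following.

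- **draw:** choose a point $x\in\mathcal X$ and set $\nu_i=\delta_x$.
- **mix$_j$**, for some $0\le j<i$: set $\nu_i=\nu_{i-1}G_{\nu_j}$.

There are $(s+1)!$ programs of length $s$. The list of chosen points is the *transcript*.

The algorithm chooses each point at random from a rounded version $\tilde\nu_{i-1}$ of $\nu_{i-1}$. Each rounded version is a distribution determined by the preceding instructions and points, and it satisfies
$$
\tilde\nu_i(x)\ge\tfrac14\max\{\nu_i(x),\,1/n\}\qquad\text{for all }x. \tag{6}
$$
Write $\mathbb Q$ for the resulting law of the transcript. At the end of the program, the algorithm solves (5) with $\nu=\tilde\nu_s$.

### 3.2. Technical lemmas

The first lemma describes a mix instruction applied to two runs at once.

**Lemma 1.** Let $\mu\ll\nu$, $\xi\ll\mu$ and $\xi\ll\omega$ be distributions. Put $\xi'=\xi G_\mu$ and $\omega'=\omega G_\nu$. Then $\xi'\ll\mu$, $\xi'\ll\omega'$, and
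$$
D(\xi'\|\omega')+\tau\Delta(\xi'\|\omega')\le D(\xi\|\omega)+\tau\sum_y\xi'T(y)\,D(\mu^y\|\nu^y).
$$

The next lemma is a crude form of the classical comparison with the spectral gap.

**Lemma 2.** We have $\kappa\ge\gamma\pi_*/8$. If $h\ne0$, $\mathbb Eh(X)=0$ and $\max|h|\le1/2$, then $\mu=(1+h)\pi$ satisfies $\Delta(\mu\|\pi)\le6R(h)D(\mu\|\pi)$.

The third lemma supplies the special distributions. Its proof follows the level-set truncation method of Bakry, Coulhon, Ledoux and Saloff-Coste (1995). As in Rothaus (1985), the spectral gap handles the part of the density near one.

**Lemma 3.** There is a universal integer $A\ge1$ with the following property. If $0<\kappa<\gamma/A$, then some distribution $\mu$ satisfies
$$
L:=D(\mu\|\pi)\ge30,\qquad \max_x\log\frac{\mu(x)}{\pi(x)}\le AL, \tag{7}
$$
and $\Delta(\mu\|\pi)\le A\kappa L$.

The last lemma concerns arithmetic, and is proved in the Appendix.

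**Lemma 4.** For rational $a$ and $\tau$, a program can be run, with rounded versions satisfying (6), in time polynomial in its length and in the binary length of $(\pi,T,a,\tau)$. Within the same time one can either report failure or return a distribution $\xi$ with $\Delta(\xi\|\pi)<aD(\xi\|\pi)$. Failure is not reported if $V(\nu_s)>3$.

### 3.3. Proof of Theorem 1 with a single-scale distribution

From now on put
$$
\varepsilon=10^{-4},\qquad H=\log(4n),\qquad M=2000AH/\varepsilon^2 .
$$
Note that $e^{2M}$ is a fixed power of $4n$.

**Proposition 5.** Suppose $\mu$ satisfies (7) and $\Delta(\mu\|\pi)\le\varepsilon aL$. Let $J$ be the least nonnegative integer with $8^JL\ge H$, and take $\tau=1/(a(J+1))$. Then some program of length $s\le2(J+1)2^J/\varepsilon$ has
$$
\mathbb Q\{V(\nu_s)>3\}\ge e^{-2M}.
$$

*Proof.* Given a program and a transcript, define $\mu_0,\dots,\mu_s$ by the same rules as the $\nu_i$, but starting from $\mu_0=\mu$. Thus mix$_j$ sets $\mu_i=\mu_{i-1}G_{\mu_j}$. Let $\mathbb P$ be the law of the transcript when each point is drawn from the current $\mu_{i-1}$. This second run is used only in the analysis.

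Write $\mathcal F_i$ for the sigma-field generated by the points chosen in the first $i$ instructions. We also use $\mathbb P$ for expectations, and write $\mathbb P[Z;E]$ for the expectation of $Z1_E$.

A *scheme* is a pair $S=(\sigma,E)$, consisting of a program $\sigma$ of some length $s$ and an event $E\in\mathcal F_s$, such that $\mu_s\ll\nu_s$ almost surely under $\mathbb P$ and
$$
\mathbb P\Big[\log_+\frac{d\mathbb P}{d\mathbb Q};E\Big]\le3bs,\qquad\text{where } b=\min(L,H). \tag{8}
$$
To a scheme attach the nonnegative numbers
$$
\begin{aligned}
\ell(S)&=\mathbb P[D(\mu_s\|\pi);E], & u(S)&=\mathbb P[D(\mu_s\|\nu_s);E],\\
g(S)&=\mathbb P[\Delta(\mu_s\|\pi);E], & v(S)&=\mathbb P[\Delta(\mu_s\|\nu_s);E].
\end{aligned}
$$
The number $u$ measures the discrepancy between the two runs. We shall show that it can be removed only by increasing $\ell$. If the search rarely succeeds, a large $\ell$ forces a large $g$, and Lemma 1 will rule that out.

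Say that a scheme $(\sigma',E')$ of length $s'$ *extends* $(\sigma,E)$ if $\sigma'$ begins with $\sigma$, $E'\subseteq E$, and
$$
\mathbb P(\mu_{s'}\mid\mathcal F_s)=\mu_s .
$$
This relation is reflexive and transitive. The rest of the proof takes five steps.

#### Step 1

We describe three operations on schemes.

*Restriction.* Replacing $E$ by a smaller event in $\mathcal F_s$ gives a scheme that extends $S$.

*Drawing.* Suppose $u(S)\le2L$. Append a draw instruction and keep the event $E$. By (6), the left side of (8) increases by at most $H$. It also increases by at most $u(S)+1/e+\log4\le3L$, because
$$
\sum_x\mu_s(x)\log_+\frac{\mu_s(x)}{\nu_s(x)}\le D(\mu_s\|\nu_s)+\frac1e .
$$
The result $S'$ is therefore a scheme, and it extends $S$. Both runs now equal the same point mass, and the Shannon entropy of $\mu_s$ is at most $\log n$. Hence
$$
u(S')=0,\qquad \ell(S')\le\ell(S)+H. \tag{9}
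$$

*Mixing.* Suppose $S$ extends a scheme $B$ that has length $j$ and event $E_B$. Append mix$_j$ to the program of $S$, keep the event $E$, and call the result $S'$. Since $G_{\mu_j}$ is $\mathcal F_j$-measurable,
$$
\mathbb P(\mu_{s+1}\mid\mathcal F_j)=\mu_jG_{\mu_j}=\mu_j . \tag{10}
$$
The extension property implies $\mu_s\ll\mu_j$ almost surely. Lemma 1 therefore applies to $(\mu,\nu,\xi,\omega)=(\mu_j,\nu_j,\mu_s,\nu_s)$. The transcript is unchanged, so $S'$ is a scheme, and it extends $B$.

Integrate the inequality of Lemma 1 over $E$. Its last term is nonnegative, so for that term we may enlarge $E$ to $E_B$. By (10) and (1), its integral is then $\tau v(B)$. The same argument with $\nu=\omega=\pi$ applies to $\ell$ and $g$. Thus
$$
\begin{aligned}
u(S')+\tau v(S')&\le u(S)+\tau v(B),\\
\ell(S')+\tau g(S')&\le\ell(S)+\tau g(B).
\end{aligned} \tag{11}
$$

#### Step 2

We construct a nested sequence of schemes. Put
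$$
w_k=\frac{8^{-k}}{200},\qquad \theta=\frac{\varepsilon L}{(J+1)2^J},\qquad \delta=\frac{5\varepsilon L}{J+1}.
$$
These choices give
$$
2^k\theta\le\delta/5\quad\text{for }k\le J,\qquad
\sum_{k=0}^J\frac{2^k\theta}{\tau}\le2\varepsilon aL,\qquad
4\varepsilon aL\tau=\frac{4\delta}5 . \tag{12}
$$
Define the penalty
$$
p(S)=\theta s+20AL\,\mathbb P(E^c),
$$
which can only increase under extension. Also define
$$
U_k=u+w_k\ell,\qquad W_k=v+w_kg,\qquad \Psi_k=U_k+2^kp .
$$

Let $B_{-1}$ be the empty program with the sure event. It has $\ell=u=L$, $g=v\le\varepsilon aL$ and $p=0$.

For $k=0,\dots,J$ in turn, let $S_k$ minimize $\Psi_k$ among all extensions of $B_{k-1}$. A minimizer exists because $\Psi_k\ge\theta s$ and there are finitely many schemes of each length. Let $B_k$ be the result of the mixing operation with $S=S_k$ and $B=B_{k-1}$. Then $B_k$ extends $B_{k-1}$, and (11) gives
$$
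U_k(B_k)+\tau W_k(B_k)\le U_k(S_k)+\tau W_k(B_{k-1}). \tag{13}
$$
Write $\ell_k,u_k,g_k,p_k$ for the values at $B_k$, and $s_k,E_k$ for its length and event.

Since $p_k=p(S_k)+\theta$, the minimality of $S_k$ gives $U_k(S_k)\le U_k(B_k)+2^k\theta$. Substitution in (13) yields
$$
W_{k+1}(B_k)+\tfrac78w_kg_k=W_k(B_k)\le W_k(B_{k-1})+2^k\theta/\tau .
$$
Sum these inequalities, using $W_0(B_{-1})\le2\varepsilon aL$ and (12). We obtain $W_k(B_{k-1})\le4\varepsilon aL$ for every $k\le J$, and
$$
\sum_{k=0}^Jw_kg_k\le5\varepsilon aL . \tag{14}
$$
Returning to (13), we find $U_k(B_k)\le U_k(S_k)+4\delta/5$. Consequently,
$$
\Psi_k(B_k)\le\Psi_k(S)+\delta\qquad\text{for every extension $S$ of $B_{k-1}$.} \tag{15}
$$

Take $S=B_{k-1}$ in (15). Since $p_k\ge p_{k-1}$, we get
$$
U_k(B_k)+p_k\le U_k(B_{k-1})+p_{k-1}+\delta .
$$
The functionals $U_k$ decrease with $k$. By induction, the left side is at most $(1+w_0)L+5\varepsilon L\le2L$. Therefore
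$$
u_k\le2L,\qquad s_k\le\frac{2(J+1)2^J}{\varepsilon},\qquad \mathbb P(E_k^c)\le\frac1{10A}. \tag{16}
$$

#### Step 3

We now change measure. Let $F_k$ be the event $\{V(\nu_{s_k})>3\}$ for the program of $B_k$. Suppose the proposition is false. By (16), we then have $\mathbb Q(F_k)<e^{-2M}$ for every $k\le J$.

Split $F_k\cap E_k$ according to whether $d\mathbb P/d\mathbb Q$ exceeds $e^M$. Markov's inequality and (8) give
$$
\mathbb P(F_k\cap E_k)\le e^M\mathbb Q(F_k)+\frac{3bs_k}M\le\frac{1+3bs_k}M .
$$
The definition of $J$ implies $b\le8^{1-J}H$ and $2^J\le2H$. With (16), this shows that
$$
2^J\,\mathbb P(F_k\cap E_k)\le\frac{2H}M+\frac{48(J+1)2^{-J}H}{\varepsilon M}\le\frac{50H}{\varepsilon M}.
$$
Put $z_k=2^k\cdot20AL\,\mathbb P(F_k\cap E_k)$. By the choice of $M$,
$$
\sum_{k=0}^Jz_k\le\varepsilon L . \tag{17}
$$

#### Step 4

We bound the $\ell_k$ from above and $u_0$ from below. Let $S$ be the restriction of $B_k$ to $E_k\setminus F_k$. Then $u(S)\le u_k$ and $2^kp(S)=2^kp_k+z_k$. Inequality (15) gives
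$$
w_k\ell_k\le w_k\ell(S)+z_k+\delta .
$$
Outside $F_k$, the choice $\xi=\mu_{s_k}$ in (5) shows that
$$
D(\mu_{s_k}\|\pi)\le D(\mu_{s_k}\|\nu_{s_k})+\Delta(\mu_{s_k}\|\pi)/a+3 .
$$
Integrate over $E_k\setminus F_k$ and use $3\le L/10$. We obtain
$$
w_k\ell_k\le w_k(u_k+L/10)+r_k,\qquad\text{where } r_k=w_kg_k/a+z_k+\delta. \tag{18}
$$
By (14) and (17), $\sum_kr_k\le11\varepsilon L$. Since $u_k\le2L$, summing (18) gives
$$
\sum_{k=0}^Jw_k\ell_k\le\frac87\cdot\frac{2.1L}{200}+11\varepsilon L=0.0131L . \tag{19}
$$
The case $k=0$ of (18) gives $\ell_0\le u_0+0.32L$.

On the other hand, let $Z=\sum_x\mu_{s_0}(x)\log(\mu(x)/\pi(x))$. Then $Z\le D(\mu_{s_0}\|\pi)$, and $Z\le AL$ by (7). Also $\mathbb PZ=L$, because $B_0$ extends $B_{-1}$. By (16),
$$
\ell_0\ge\mathbb P[Z;E_0]\ge L-AL\,\mathbb P(E_0^c)\ge0.9L .
$$
It follows that
$$
u_0\ge0.58L . \tag{20}
$$

#### Step 5

Finally we bound $u_0$ from above. For $k<J$, apply (15) at level $k$ with $S=B_{k+1}$, and at level $k+1$ with $S=B_k$:
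$$
\begin{aligned}
u_k-u_{k+1}&\le w_k(\ell_{k+1}-\ell_k)+2^k(p_{k+1}-p_k)+\delta,\\
u_k-u_{k+1}&\ge w_{k+1}(\ell_{k+1}-\ell_k)+2^{k+1}(p_{k+1}-p_k)-\delta .
\end{aligned}
$$
Subtract the second inequality from twice the first. The penalties cancel, leaving
$$
u_k-u_{k+1}\le15w_{k+1}\ell_{k+1}+3\delta . \tag{21}
$$

At level $J$, apply (15) to the scheme obtained from $B_J$ by drawing, which (16) permits. By (9), (12) and the definition of $J$,
$$
u_J\le w_JH+2^J\theta+\delta\le L/200+3\delta .
$$
Add this to the inequalities (21) and use (19):
$$
u_0\le15(0.0131L)+L/200+15\varepsilon L=0.203L .
$$
This contradicts (20). $\square$

### 3.4. Proof of Theorem 1 in general

The algorithm collects candidate distributions. Each carries a label that is an upper bound for its ratio $\Delta(\cdot\|\pi)/D(\cdot\|\pi)$. The candidate with the smallest label is returned.

First compute a rational $h$ as in Lemma 2 with $\hat\gamma:=R(h)\le2\gamma$. This is an eigenvector computation. It takes polynomial time because a nonzero eigenvalue of a rational matrix is at most exponentially small in a polynomial of the input length. The first candidate is $(1+h)\pi$, with label $6\hat\gamma$. If $\gamma=0$, this candidate has ratio zero and the algorithm stops.

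Otherwise $\kappa>0$, by Lemma 2. The algorithm then runs through

- all powers of two $a$ with $\hat\gamma\pi_*/16\le a\le2\hat\gamma/\varepsilon$;
- all integers $J\ge0$ with $8^{J-1}\le H$, taking $\tau=1/(a(J+1))$;
- all programs of length at most $2(J+1)2^J/\varepsilon$.

It executes each combination independently $\lceil2e^{2M}\rceil$ times. Every distribution returned by Lemma 4 becomes a candidate with label $a$.

The programs have length $O(H^{1/3}\log H)$, so their number is $\exp(O(H^{1/3}\log^2H))=O(n)$. There are $O(1+\log(1/\pi_*))$ thresholds. The total running time is therefore polynomial.

If $\kappa\ge\gamma/A$, the first label is at most $12A\kappa$. If $\kappa<\gamma/A$, take $\mu$ from Lemma 3. By Lemma 2, one of the thresholds lies in $[A\kappa/\varepsilon,\,2A\kappa/\varepsilon]$. Proposition 5 applies to this threshold. With probability at least $1-e^{-2}>2/3$, some execution then returns a candidate with label at most $2A\kappa/\varepsilon$. Theorem 1 follows with $C=2A/\varepsilon$. $\square$

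**Remark.** Enumerating all transcripts gives a deterministic algorithm with the same factor. Its running time is $n^{O(H^{1/3}\log H)}$ times a polynomial in the input length.

## 4. Proof of Theorem 2

The constants $\alpha$ and $\kappa(\pi,P)$ are not comparable in general. We instead apply Theorem 1 to a resolvent at a small time. Put
$$
t=\frac{\pi_*}{64C},\qquad T=\big((1+t)I-tP\big)^{-1}.
$$
The matrix $T$ is stochastic, has positive entries, and satisfies $\pi T=\pi$. Both $\pi$ and $T$ can be computed exactly in polynomial time.

If $\mu=\xi T$ and $f=\mu/\pi$, then $\xi=\mu+t(\mu-\mu P)$. Expanding $D(\xi\|\pi)=D(\xi\|\mu)+\sum_x\xi(x)\log f(x)$ gives the identity
$$
\Delta(\xi\|\pi)=t\,\mathcal I(\mu)+D(\xi\|\mu). \tag{22}
$$
By stationarity, we also have
$$
\mathcal I(\mu)=\sum_{x,x'}\pi(x)P(x,x')\,d(f(x),f(x')). \tag{23}
$$
Thus $\mathcal I$ is convex. Letting $f$ tend to one in any nonconstant direction shows that $\alpha\le4$.

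We claim that
$$
\kappa(\pi,T)\le8t\alpha . \tag{24}
$$
Take a strictly positive $\mu_1\ne\pi$, and let $\mu=f\pi=(\mu_1+\pi)/2$. Convexity gives $\mathcal I(\mu)\le\mathcal I(\mu_1)/2$.

We also have $D(\mu\|\pi)\ge D(\mu_1\|\pi)/8$, because $d((1+s)/2,1)\ge d(s,1)/8$. For $s\le1$ this inequality follows from (3). For $s\ge1$ it follows from the formula
$$
d(s,1)=(s-1)^2\int_0^1\frac{1-z}{1+z(s-1)}\,dz .
$$

Since $1/2\le f\le1/\pi_*$ and $t\le\pi_*/4$, the vector $\xi=\mu+t(\mu-\mu P)$ is a distribution. By (3), Jensen's inequality and (23),
$$
\begin{aligned}
D(\xi\|\mu)&\le2t^2\sum_{x}\frac{(\mu(x)-\mu P(x))^2}{\pi(x)}\\
&\le2t^2\sum_{x,x'}\pi(x)P(x,x')(f(x)-f(x'))^2
\le\frac{4t^2}{\pi_*}\,\mathcal I(\mu)\le t\,\mathcal I(\mu).
\end{aligned}
$$
Now (22) and the inequality $D(\xi\|\pi)\ge D(\mu\|\pi)$ yield
$$
\kappa(\pi,T)\le\frac{2t\,\mathcal I(\mu)}{D(\mu\|\pi)}\le\frac{8t\,\mathcal I(\mu_1)}{D(\mu_1\|\pi)} .
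$$
Taking the infimum over $\mu_1$ proves (24).

Run the algorithm of Theorem 1 on $(\pi,T)$ to obtain a distribution $\xi$, and return $\mu=\xi T$. This distribution is strictly positive, and it differs from $\pi$ because $T$ is invertible. With probability at least $2/3$,
$$
\Delta(\xi\|\pi)\le8Ct\alpha\,D(\xi\|\pi)\le\tfrac12D(\xi\|\pi).
$$
On this event $D(\xi\|\pi)\le2D(\mu\|\pi)$. Identity (22) then gives $\mathcal I(\mu)\le16C\alpha D(\mu\|\pi)$. $\square$

## 5. Proofs of the technical lemmas

### 5.1. Proof of Lemma 1

Suppose $\mu(x)>0$ and $T(x,y)>0$. Then $\mu T(y)>0$, so $\mu^y\ll\mu$ and $\mu^y\ll\nu^y$. It follows that $K_\mu$ preserves the support of $\mu$, and that $K_\mu(x,\cdot)\ll K_\nu(x,\cdot)$ on that support. This gives $\xi'\ll\mu$ and $\xi'\ll\omega'$.

The distributions $\xi'K_\mu$ and $\omega'K_\nu$ are marginals of the joint laws $\xi'T(y)\mu^y(x)$ and $\omega'T(y)\nu^y(x)$. Data processing and the chain rule give
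$$
D(\xi'K_\mu\|\omega'K_\nu)\le D(\xi'\|\omega')-\Delta(\xi'\|\omega')+\sum_y\xi'T(y)D(\mu^y\|\nu^y).
$$
By the definition of the resolvents,
$$
(1+\tau)\xi'=\xi+\tau\xi'K_\mu,\qquad(1+\tau)\omega'=\omega+\tau\omega'K_\nu .
$$
Joint convexity of relative entropy therefore gives
$$
(1+\tau)D(\xi'\|\omega')\le D(\xi\|\omega)+\tau D(\xi'K_\mu\|\omega'K_\nu).
$$
Combine the two inequalities and cancel the finite quantity $\tau D(\xi'\|\omega')$. $\square$

### 5.2. Proof of Lemma 2

Abbreviate $f(X)$ to $f$ and $\bar f(Y)$ to $\bar f$. For a density $f$, (3) and (4) give
$$
\Delta(f\pi\|\pi)\ge\mathbb E\big(\sqrt f-\sqrt{\bar f}\,\big)^2\ge\gamma\operatorname{Var}\sqrt f\ge\frac\gamma2\,\mathbb E(\sqrt f-1)^2 . \tag{25}
$$
The last step uses $1-(\mathbb E\sqrt f)^2\ge1-\mathbb E\sqrt f$. Since $f\le1/\pi_*$, we also have
$$
D(f\pi\|\pi)\le\mathbb E(f-1)^2\le(4/\pi_*)\,\mathbb E(\sqrt f-1)^2 .
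$$
The first assertion follows.

For $f=1+h$, both $f$ and $\bar f$ lie in $[1/2,3/2]$. By (3) and (4), $\Delta(\mu\|\pi)\le2\,\mathbb E\operatorname{Var}(h(X)\mid Y)$ and $D(\mu\|\pi)\ge\mathbb Eh(X)^2/3$. $\square$

### 5.3. Proof of Lemma 3

Choose a density $f$ for which $D_f=D(f\pi\|\pi)>0$ and $\Delta_f=\Delta(f\pi\|\pi)\le2\kappa D_f$. By (25),
$$
q:=\mathbb E(\sqrt f-1)^2\le4D_f/A .
$$

We first select a scale. Put
$$
m_j=\mathbb E\,f\,1\{2^j\le\log f<2^{j+1}\},\qquad t_j=\sum_{i\ge j}m_i,\qquad \Sigma=\sum_{j\ge11}2^jm_j .
$$
Where $\log f<2^{11}$, inequality (3) bounds $d(f,1)$ by a universal multiple of $(\sqrt f-1)^2$. Elsewhere $d(f,1)\le f\log f$. Also $f\le4(\sqrt f-1)^2$ when $f\ge4$. Hence, for a universal constant $C_0$,
$$
D_f\le C_0q+2\Sigma,\qquad 2^9m_9+2^{10}m_{10}\le C_0q .
$$

Call $j\ge11$ *good* if $m_j>0$ and $t_{j-2}\le16m_j$. The other indices contribute to $\Sigma$ at most
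$$
\frac1{16}\sum_{j\ge11}2^jt_{j-2}\le\frac12\sum_{i\ge9}2^im_i\le\frac{\Sigma+C_0q}2 .
$$
If $A\ge24C_0$, it follows that
$$
\sum_{j\text{ good}}2^jm_j\ge\frac{D_f-3C_0q}4\ge\frac{D_f}8 . \tag{26}
$$

Localize the entropy loss by defining
$$
\Delta_j=\mathbb E\int_{\langle f,\bar f\rangle}\frac{|f-z|}z\,1\{2^{j-2}<\log z<2^{j+1}\}\,dz .
$$
Each $z$ lies in at most three of these windows. By (2) and (4), $\sum_j\Delta_j\le3\Delta_f\le6\kappa D_f$. Comparison with (26) yields a good $j$ for which
$$
\Delta_j\le48\kappa\lambda m,\qquad\text{where }\lambda=2^j\text{ and }m=m_j . \tag{27}
$$
Put $\Lambda=\lambda+\log(1/m)$. Since $m\le1$, we have $\Lambda\ge\lambda\ge2048$.

We next truncate $f$ at this scale. Choose $\zeta$ at random, with $\log\zeta$ uniform on $[\lambda/4,\lambda/2]$, and let
$$
\psi(z)=m+\big(\min(z,e^{2\lambda})-\zeta\big)_+ .
$$
The function $\psi$ is positive, nondecreasing and 1-Lipschitz. A change of variables in (2) gives
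$$
d(\psi(s),\psi(t))\le\int_{\langle s,t\rangle}|s-z|\,\frac{\psi'(z)}{\psi(z)}\,dz .
$$
The ratio $\psi'(z)/\psi(z)$ vanishes unless $e^{\lambda/4}<z<e^{2\lambda}$. In that range, partial fractions bound its average over $\zeta$ by
$$
\frac4\lambda\int_{e^{\lambda/4}}^{\min(z,e^{\lambda/2})}\frac{d\zeta}{\zeta(m+z-\zeta)}
\le\frac4{\lambda z}\Big(\frac\lambda4+\log\frac{m+z}m\Big)\le\frac{12\Lambda}{\lambda z}.
$$
By (27), we can fix a value of $\zeta$ for which
$$
\mathbb E\,d(\psi(f),\psi(\bar f))\le576\kappa\Lambda m .
$$

Let $Z=\mathbb E\psi(f)$ and $\mu=\psi(f)\pi/Z$. Because $j$ is good, $m\le Z\le m+t_{j-2}\le17m$. The variational formula in (4) and the upper truncation now give
$$
\Delta(\mu\|\pi)\le576\kappa\Lambda,\qquad
\max_x\log\frac{\mu(x)}{\pi(x)}\le\log\frac{m+e^{2\lambda}}m\le3\Lambda .
$$

On the set $\Gamma=\{\lambda\le\log f<2\lambda\}$ we have $\psi(f)\ge f/2$. Thus $\mu(\Gamma)\ge1/34$, whereas $\pi(\Gamma)\le me^{-\lambda}=e^{-\Lambda}$. By data processing,
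$$
L\ge\mu(\Gamma)\log\frac1{\pi(\Gamma)}-\log2\ge\frac\Lambda{34}-\log2\ge\frac\Lambda{35}\ge30 .
$$
Any integer $A\ge\max(24C_0,\,35\cdot576)$ has the required properties. $\square$

## 6. Appendix

This appendix proves Lemma 4. Exact rational arithmetic could make the lengths of the numbers grow too quickly under nested resolvents, so we use floating-point arithmetic without subtraction.

The entries of $K_\nu$ are obtained from $\nu$, $\pi$ and $T$ by additions, multiplications, divisions and tests for zero. The same is true of $\xi G_\nu$. This is the absorption law of a chain that starts from $\xi$ and, at each step, either moves by $K_\nu$ or, with probability $1/(1+\tau)$, enters an absorbing copy of its current state.

Eliminate the nonabsorbing states one at a time, as in Grassmann, Taksar and Heyman (1985). Removing a state $z$ replaces the transition probabilities $p(x,x')$ by
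$$
p(x,x')+\frac{p(x,z)\,p(z,x')}{\sum_{x''\ne z}p(z,x'')},
$$
and updates the initial law in the same way. The denominator is at least $1/(1+\tau)$.

A program is thus evaluated by a polynomial number $N$ of operations on nonnegative numbers. Zeros are represented exactly. For a positive number, measure error by the absolute logarithm of the ratio of its computed value to its true value. The error of a result is at most the sum of the errors of its two arguments and one rounding error. Mantissas of $O(N)$ bits, with exponents of polynomial length, therefore give every $\nu_i(x)$ within one percent.

Average the computed vector with the uniform distribution, normalize, and round to a dyadic distribution with $O(\log n)$ bits per entry. The result satisfies (6) and can be sampled exactly. We use the same precision for all programs up to the maximal length, so the law $\mathbb Q$ is consistent under appending instructions.

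It remains to solve (5) for $\tilde\nu_s$. The objective is at most $\log(1/\pi_*)$, and its value at $\pi$ is at least $-\log(4n)$. Choose a rational $\beta$ between one half of $1/(10\log(4n/\pi_*))$ and that number. By concavity, restricting to the polytope $\{\xi\ge\beta\pi\}$ lowers the maximum by at most $1/10$.

On this polytope the objective can be evaluated to any absolute accuracy in time polynomial in the input length and the number of digits required. Its Lipschitz constant has polynomial binary length. The ellipsoid method (Grötschel, Lovász and Schrijver, 1988, Chapter 4) therefore finds, in polynomial time, a rational point $\xi$ whose value is within $1/10$ of the restricted maximum.

Evaluate the objective at $\xi$ to within $1/10$. Return $\xi$ if the computed value exceeds one, and report failure otherwise. A returned point has a positive objective, so $\Delta(\xi\|\pi)<aD(\xi\|\pi)$. If $V(\nu_s)>3$, then (6) gives $V(\tilde\nu_s)>3-\log4>1.6$, and failure is not reported. $\square$
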